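# Non-isotopic symplectic surfaces of positive square

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a connected symplectic surface in a closed symplectic 4-manifold, with $F^2>0$ and $K\cdot F>0$. We show that every large even multiple of $[F]$ contains infinitely many connected symplectic surfaces whose complements have pairwise non-isomorphic fundamental groups. It follows that infinite non-isotopic families exist in every closed symplectic 4-manifold, except possibly in the del Pezzo manifolds and in those with torsion canonical class.

## 1. Introduction

Throughout, $(M,\omega)$ is a closed connected symplectic 4-manifold with canonical class $K$. Surfaces are closed and smoothly embedded.

### Previous results

Fintushel and Stern [FS1] proved that if $M$ is simply connected and $T$ is a c-embedded symplectic torus, then each class $2m[T]$, $m\ge2$, contains infinitely many pairwise non-isotopic symplectic tori. They asked whether this happens in higher genus, and which manifolds have only finitely many isotopy classes in each homology class. The main later results are these.

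* **Tori.** After work of Etgü–Park [EP] and Vidussi [V], Fintushel and Stern [FS2] obtained all classes $m[T]$, $m\ge 2$, for any square-zero symplectic torus $T$ in a simply connected $M$ with $b^+>1$.
* **Higher genus.** Smith [S] and Hays–Park [HP] found families in products of surfaces; see [APY] for recent work with such multisections. Park, Poddar and Vidussi [PPV] found families of every genus $\ge2$ in specially constructed simply connected manifolds.
* **Positive square.** Moishezon [Mo] found families of *singular* plane curves; see also [ADK]. Auroux found *disconnected* symplectic surfaces dual to multiples of $[\omega]$ in $T^4$; see [Gi].

The infinite families of smooth connected surfaces in these papers all have square zero, and each requires a square-zero symplectic surface as input. The case of other self-intersections is listed as open in [FS2]. I know of no earlier result that applies to an arbitrary surface of general type.

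### New results

Call a homology class *rich* if it contains infinitely many connected $\omega$-symplectic surfaces whose complements have pairwise non-isomorphic fundamental groups. No homeomorphism of $M$ takes one such surface to another. In particular, they are pairwise non-isotopic.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $F\subset M$ be a connected symplectic surface of genus $g$ and self-intersection $d$. Then $2m[F]$ is rich in each of these cases:*

*(a) $0<d<2g-2$ and $m\ge Cd$;*

*(b) $d=0$, $g\ge1$ and $m\ge2$.*

*The surfaces can be placed in any neighbourhood of $F$. In case (a), none of them is smoothly isotopic to a complex curve for any complex structure on the oriented manifold $M$.*

By adjunction, $d<2g-2$ means $K\cdot F>0$. Part (a) is the main result. Part (b) is easier and follows Smith's idea. It contains the theorem of [FS1], with a stronger conclusion and with no hypothesis on $\pi_1(M)$ or on vanishing cycles.

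**Corollary 2.** *If $K\cdot[\omega]>0$, then $M$ has a rich class of positive square. If $[\omega]$ is also integral, then the Poincaré dual of $k[\omega]$ is rich for infinitely many $k$, and the surfaces can be chosen so that their exteriors admit no Weinstein structure.*

By contrast, for large $k$ Donaldson's surfaces in these classes are unique up to isotopy [A] and have Weinstein exteriors [Gi].

Corollary 2 applies to every Kähler surface of general type, including the Barlow surface and the fake projective planes. Thus the conjecture recorded in the introduction of [FS2], that symplectic surfaces are isotopic to holomorphic curves whenever $b^+=1$ and $c_1^2>0$, is false in that generality.

**Corollary 3.** *$(M,\omega)$ has a rich class unless $K$ is torsion or $M$ is diffeomorphic to $S^2\times S^2$ or to $\mathbb{CP}^2\#k\overline{\mathbb{CP}}^2$ with $0\le k\le8$. If $\omega$ is Kähler, the exception for torsion $K$ is unnecessary.*

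For Kähler surfaces, this reduces the finiteness question of [FS1] to the del Pezzo manifolds, where finiteness is conjectured. We do not treat those manifolds, odd multiples of $[F]$, or surfaces with $F^2>0$ and $K\cdot F\le0$.

### Method and credits

We write the $d$-th power of the full twist as a product of $\lfloor d/2\rfloor+2$ commutators and of positive half twists, all preserving a colouring by a large dihedral group. Sections 2 and 3 construct this factorization. Section 4 turns it into a surface, and Section 5 distinguishes the surfaces.

The two rotations in Section 3 are modelled on the inclusion of $PSL_2(\mathbb Z)$ in Thompson's group $T$ (see [GS]). Lemma 7 adapts the displacement trick of Burago, Ivanov and Polterovich [BIP]. Detection by dihedral quotients is a variant of Smith's use of double covers.

## 2. Coloured braids

Write $[a,b]=aba^{-1}b^{-1}$. Let $\Delta^2$ be the full twist in the braid group $B_n$. A *half twist* is a conjugate of $\sigma_1$. For any group $G$, the group $B_n$ acts on the left on *colourings* $c\in G^n$ by
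$$\sigma_i(\dots,c_i,c_{i+1},\dots)=(\dots,c_ic_{i+1}c_i^{-1},c_i,\dots).$$
In a product of braids, the rightmost factor acts first.

Let $H_c$ be the stabilizer of $c$. Let $P_c\subset H_c$ be the monoid generated by the half twists that fix $c$. Then $bP_cb^{-1}=P_{bc}$ for every braid $b$.

For $f,f'\in H_c$, write $f\succeq f'$ if $f\in f'P_c$. Since $P_c$ is invariant under conjugation in $H_c$, this relation is transitive and compatible with products. It also satisfies a deletion rule:
$$f_1hf_2\in H_c,\quad h\in P_{f_2c}\quad\Longrightarrow\quad f_1hf_2\succeq f_1f_2. \tag{1}$$

Partition the strands into consecutive *bunches*. A braid on the set of bunches has a *cable* in $B_n$, obtained by using parallel strands. We use three standard facts.

* **(C1)** Conjugation by a cable takes a braid supported in one bunch to the same braid in that bunch's new position. In particular, the cable of a pure braid commutes with braids supported in single bunches.
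* **(C2)** Let adjacent bunches have colourings $V,W$, with products $v,w$. Their positive crossing gives $(vWv^{-1},V)$, and their negative crossing gives $(W,w^{-1}Vw)$. The full twist on $V$ conjugates its entries by $v$.
* **(C3)** $\Delta^2$ is the cable of the full twist on the set of bunches, multiplied by the full twists on the individual bunches.

Fix an odd prime $p$, and take
$$G=D_p=\langle x,y\mid x^2=y^2=(xy)^p=1\rangle .$$
The elements $x$ and $y$ are conjugate.

**Lemma 4.** *Suppose two bunches are single strands coloured $x$ and $y$, and another bunch $Z$ has product $1$. For any $u\in G$, the cable of some pure braid conjugates all entries of $Z$ by $u$ and changes no other entry.*

*Proof.* By (C2), $Z$ can cross a neighbour $V$ in either direction without changing the colours of $V$. One sign of the crossing leaves $Z$ unchanged, and the other conjugates it by $v^{\pm1}$.

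Move $Z$ past the strand coloured $x$ and back to its place. Choose the signs so that exactly one crossing conjugates $Z$, namely a crossing with that strand. This realizes $u=x$. The case $u=y$ is the same, and $x,y$ generate $G$. ∎

A *block* is a bunch of two strands coloured $X=(x,x)$ or $Y=(y,y)$. A *word* in $X,Y$ is thus a colouring with product $1$. Let $s_i$ be the positive crossing of blocks $i$ and $i+1$. The $s_i$ generate the *block braids*, which act on words by permuting letters. If letters $i$ and $i+1$ of $w$ agree, then $s_i\in P_w$.

For a block braid $f$ acting on a word $w$, let $\ell_w(f)$ be the signed number of crossings between an $X$ block and a $Y$ block. This number is additive under composition.

**Lemma 5.** *Suppose a block braid $f$ fixes a word $w$ containing both letters, and $\ell_w(f)=0$. Then $f$ is a product of elements $us_1^{\pm1}u^{-1}$, where $u$ is a block braid and $u^{-1}w$ begins with two equal letters. The expression does not depend on $p$.*

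*Proof.* After conjugating, assume $w=X^aY^b$. Its stabilizer in the block braid group is generated by $B_a\times B_b$ and the pure braids. Each standard pure braid generator either lies in $B_a\times B_b$ or is conjugate to $s_a^2$ by an element of $B_a\times B_b$.

So the stabilizer, modulo the normal closure of $\{s_i:i\ne a\}$, is cyclic and generated by $s_a^2$. The homomorphism $\ell_w$ kills these $s_i$ and sends $s_a^2$ to $2$. Hence its kernel is that normal closure. Finally, $s_i=us_1u^{-1}$, where $u$ moves blocks $1,2$ in parallel to positions $i,i+1$. ∎

## 3. A factorization of the full twist

Let $n=2m$ with $m\ge13$. Put $R=XX$ and $U=XY$, and fix the colouring
$$c=RUU\,RUU\,X^{m-12}. \tag{2}$$
Divide the first 24 strands into six bunches of four. Call the remaining strands the *core*. Let $\Theta\in P_c$ be the full twist on the core, and put $z=\Delta^2\Theta^{-1}$.

Let $w=RUURU$ be the colouring of the first 20 strands. Call $h\in B_{20}$ *elementary* if $h=us_1u^{-1}$ for some $u\in B_{20}$ such that $u^{-1}w$ is a word beginning with two equal letters. Elementary braids lie in $P_w\subset P_c$.

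**Lemma 6.** *There is an integer $k_0$, independent of $p$ and $m$, with the following property. There are $a,b,e\in H_c$ and elementary braids $h_1,\dots,h_{k_0}$ such that*
$$z=[a,b]\,e^6,\qquad ze=ez,\qquad e\succeq h_1^{-1}\cdots h_{k_0}^{-1}.$$

*Proof.* **Step 1: a rotation.** Let $t_i$, $1\le i\le5$, be the positive crossing of bunches $i$ and $i+1$. Let $\Theta'$ be the full twist on the sixth bunch together with the core. Put
$$A=\Theta'\Theta^{-1},\qquad \tau=t_1t_2t_3t_4t_5A .$$
We have
$$A=\prod_{i=21}^{24}(\sigma_i\sigma_{i+1}\cdots\sigma_{n-1}\sigma_{n-1}\cdots\sigma_{i+1}\sigma_i),$$
so $A$ is a positive word in $\sigma_{21},\dots,\sigma_{n-1}$. We claim that
$$\tau^6=z,\qquad \tau\sigma_j\tau^{-1}=\sigma_{j+4}\quad(1\le j\le19). \tag{3}$$

Let $\theta_i$ be the full twist on bunch $i$. By (C3), $\tau=\tau_0\theta_6$, where $\tau_0$ is the cable of $\sigma_1\cdots\sigma_5\sigma_6^2\in B_7$. The sixth power of this standard periodic braid is the full twist of $B_7$. By (C1) and (C3), $\tau^6=\tau_0^6\theta_1\cdots\theta_6=z$.

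For the second identity, $A$ commutes with $B_{20}$, and $t_1\cdots t_5$ moves the first 20 strands in parallel four places to the right.

Suppose each of the six bunches is coloured $R$ or $U$, and the core is coloured as in (2). By (C2), $\tau$ permutes these six colours cyclically, moving the last to the front, and fixes the colours of the core.

**Step 2: two roots of $z$.** By Lemma 4, there is $\nu\in B_{12}$ with $\nu(RUR)=UUU$. Put $\mu=\nu t_3$. Then
$$t_3c=RURUUU\,X^{m-12},\qquad \mu c=U^6X^{m-12}.$$
Hence both
$$\alpha=\tau^3\quad\text{and}\quad\beta=\mu^{-1}\tau^2\mu$$
lie in $H_c$. Since $z$ commutes with $\mu$, we have $\alpha^2=\beta^3=z$.

Put $e=\alpha\beta^{-1}$ and $e'=\beta^2\alpha^{-1}$. Both commute with $z$. Also $e'e=\beta$ and $ee'e=\alpha=e'ee'$.

Set $v_j=e^j(e'e^{-1})e^{-j}$. The braid relation gives
$$v_0^{-1}v_1=e(e'^{-1}ee')e^{-2}=e^2e'e^{-3}=v_2,$$
so $v_{j+2}=v_j^{-1}v_{j+1}$ for all $j$. In particular $v_0v_2=v_1$ and $v_4=v_1^{-1}v_0v_1^{-1}v_0^{-1}v_1$. Therefore
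$$z=(v_0e^2)^3=v_0v_2v_4\,e^6=[v_0,v_1^{-1}]\,e^6 .$$
Take $a=v_0$ and $b=v_1^{-1}$.

**Step 3: reduction to 20 strands.** Let $\nu'$ be $\nu$ shifted to strands $9,\dots,20$. By (3), $\tau^2\mu\tau^{-2}=\nu't_5$. Thus
$$e=\tau(\tau^2\mu^{-1}\tau^{-2})\mu=t_1t_2t_3t_4t_5\,A\,t_5^{-1}\nu'^{-1}\nu t_3 .$$
In this product, $A$ acts on the colouring
$$c'=t_5^{-1}\nu'^{-1}\nu t_3\,c=UURUUR\,X^{m-12}.$$
Strands $21,\dots,n$ of $c'$ all have colour $x$, so $A\in P_{c'}$. Put $\delta=t_1t_2t_3t_4$. By (1),
$$e\succeq\eta:=\delta\nu'^{-1}\nu t_3\in B_{20}.$$
Since $\nu'=\delta^2\nu\delta^{-2}$, we can write
$$\eta=t_3^{-1}\,(t_3\delta^3)\,(\nu^{-1}\delta^{-2}\nu)\,t_3. \tag{4}$$

**Step 4: elementary factors.** Put
$$w_1=t_3w=RURUU,\qquad w_2=\nu w_1=U^5.$$
The block braid $t_3\delta^3$ fixes $w_1$, and $\delta^{-2}$ fixes $w_2$.

A positive crossing of $U$ with either $R$ or $U$ contributes $2$ to $\ell$. A crossing of $R$ with $R$ contributes $0$. Exactly one of the thirteen crossings of $t_3\delta^3$ is of the latter kind. So
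$$\ell_{w_1}(t_3\delta^3)=24,\qquad \ell_{w_2}(\delta^{-2})=-16 .$$

Consider the pure block braid
$$\kappa=(s_6s_5\cdots s_1s_1\cdots s_5s_6)^2\,s_7^{-28}.$$
It treats the first twelve strands as one bunch, so it commutes with $\nu$ by (C1). In both $w_1$ and $w_2$, blocks 7 and 8 are $X$ and $Y$. Among the first six blocks, $w_1$ has one $Y$ and $w_2$ has three. Hence
$$\ell_{w_1}(\kappa)=4-28=-24,\qquad \ell_{w_2}(\kappa)=12-28=-16 .$$

Put $f_1=t_3\delta^3\kappa$ and $f_2=\kappa^{-1}\delta^{-2}$. Then $f_i$ fixes $w_i$ and $\ell_{w_i}(f_i)=0$. By (4),
$$\eta=(t_3^{-1}f_1t_3)\,\bigl((\nu t_3)^{-1}f_2(\nu t_3)\bigr).$$

Apply Lemma 5 to $f_1$ and $f_2$. This writes $\eta$ as a product of elementary braids and their inverses. The braids $f_1,f_2$ do not depend on $p$ or $m$, so neither does the number $k_0$ of inverse factors. Delete the other factors using (1). ∎

The braids $h_j$ do not involve the sixth bunch, which carries both colours $x$ and $y$. The next lemma uses that bunch to absorb all the negative factors into a single commutator.

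**Lemma 7.** *Let $h_1,\dots,h_k$ be elementary, and suppose $m\ge12+10k$. Then there are $a',b'\in H_c$ with*
$$h_1^{-1}\cdots h_k^{-1}\,\Theta\succeq[a',b'].$$

*Proof.* Write $f=h_1^{-1}\cdots h_k^{-1}$ and $h_j=u_js_1u_j^{-1}$ as in the definition. For $1\le j\le k$, call blocks $10j+3,\dots,10j+12$ the *$j$-th window*. The windows are disjoint and lie in the core.

By (C3), $\Theta$ equals $(s_{13}\cdots s_{m-1})^{m-12}$ times the full twists on the core blocks. All these factors lie in $P_c$. By deletion,
$$f\Theta\succeq f\,s_{13}s_{23}\cdots s_{10k+3}=:\psi .$$

We show that $\psi$ is a commutator in $H_c$. For this we may replace $(c,\psi)$ by $(bc,b\psi b^{-1})$ for any braid $b$. We do so three times.

1. Regard the first 20 strands as one bunch, and the next four strands as separate bunches. In each window, regard the first two blocks as one bunch. Let every other block be its own bunch. By repeated use of Lemma 4, the cable of a pure braid recolours window $j$ by the word $u_j^{-1}w$, for every $j$, and changes nothing else. By (C1), this cable commutes with $\psi$.
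2. Apply $u_j$ in window $j$. That window now has colouring $w$ and carries the braid $h_j$.
3. Move strands $21,\dots,24$, as one bunch, to the right of all the windows. By (C2), no bunch changes colour.

The colouring now begins with $k+1$ copies of $w$. The braid is $(f,h_1,\dots,h_k)$ on these copies and is trivial elsewhere.

Let $\rho$ be the cable of $\sigma_1\cdots\sigma_k$ on these $k+1$ bunches. Put $\phi=(\phi_0,\dots,\phi_k)$, where $\phi_j=h_j\cdots h_1f$. Both $\rho$ and $\phi$ fix the colouring. We have $\phi_0=f$ and $\phi_k=1$, so (C1) gives
$$[\phi,\rho]=(\phi_0\phi_k^{-1},\ \phi_1\phi_0^{-1},\ \dots,\ \phi_k\phi_{k-1}^{-1})=(f,h_1,\dots,h_k).\qquad∎$$

**Proposition 8.** *Let $C=13+60k_0$. Suppose $0<d<2g-2$ and $m\ge Cd$. For every odd prime $p$, there is a factorization in $B_{2m}$*
$$\Delta^{2d}=\prod_{i=1}^g[a_i,b_i]\cdot\gamma_1\cdots\gamma_r, \tag{5}$$
*where the $\gamma_j$ are half twists, and all $a_i,b_i,\gamma_j$ fix the $D_p$-colouring (2).*

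*Proof.* By Lemma 6,
$$\Delta^{2d}=z^d\Theta^d=[a,b]^d\,e^{6d}\,\Theta^d\succeq[a,b]^d\,(h_1^{-1}\cdots h_{k_0}^{-1})^{6d}\,\Theta .$$
Lemma 7 with $k=6dk_0$ gives $\Delta^{2d}\succeq[a,b]^d[a',b']$.

By Culler's theorem [C], in any group $[a,b]^d$ is a product of $\lfloor d/2\rfloor+1$ commutators. Apply this in $H_c$. The inequality $d<2g-2$ is equivalent to $g\ge\lfloor d/2\rfloor+2$. Adding trivial commutators if necessary gives (5). ∎

## 4. From factorizations to surfaces

We recall the standard braid monodromy construction. Let $F\subset M$ be a connected symplectic surface of genus $g$ and square $d\ge0$. Its $\omega$-orthogonal normal bundle $L$ is a complex line bundle of degree $d$. Identify a small tubular neighbourhood $N$ of $F$ with a disc bundle in $L$, and put $E=M\setminus\operatorname{int}N$.

**Lemma 9.** *There are elements $\zeta,\bar a_i,\bar b_i\in\pi_1(E)$ with the following property. Every factorization (5) in $B_n$, with the $\gamma_j$ half twists, gives a symplectic surface $\Sigma\subset N$ in the class $n[F]$. It is a branched cover of $F$ with that braid monodromy.*

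*For any group $G$, homomorphisms $\pi_1(M\setminus\Sigma)\to G$ correspond bijectively to pairs $(\varphi,c)\in\operatorname{Hom}(\pi_1E,G)\times G^n$ satisfying*
$$\begin{aligned}
c_1\cdots c_n&=\varphi(\zeta),& \gamma_jc&=c,\\
a_ic&=\varphi(\bar a_i)^{-1}c\,\varphi(\bar a_i),\qquad& b_ic&=\varphi(\bar b_i)^{-1}c\,\varphi(\bar b_i).
\end{aligned} \tag{6}$$
*The entries of $c$ are the images of meridians of $\Sigma$.*

*Proof.* Write $F=F_0\cup D$ with $D$ a disc, and trivialize $L$ over each piece. Over $D$, take $n$ distinct constant sections. In the trivialization over $F_0$, they trace the braid $\Delta^{2d}$ along $\partial F_0$.

Choose $r$ small disjoint discs in $F_0$. Over each of them, take the curve $\xi^2=t$ together with $n-2$ constant sections disjoint from it. Here $t$ is a positively oriented coordinate on the disc and $\xi$ is the fibre coordinate. The boundary braid is a half twist.

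Let $F_1$ be $F_0$ minus the interiors of these discs. Relation (5) allows us to extend the boundary data to a smooth map from $F_1$ to the space of $n$-point subsets of $\mathbb C$, with monodromies $a_i,b_i,\gamma_j$. We obtain an embedded surface $\Sigma\subset L$ of degree $n$ over $F$.

Now scale the fibres by a small $\varepsilon>0$. Over $F_1$, the sheets converge in $C^1$ to the zero section, so they become symplectic. Over each of the $r$ discs, $\Sigma$ is holomorphic for the product complex structure. This structure is tamed by $\omega$ along the zero section, and hence near it. So $\Sigma$ is symplectic for small $\varepsilon$.

Over $F_1$, the space $N\setminus\Sigma$ is a bundle of $n$-punctured discs, with a section in $\partial N$. Its fundamental group is the semidirect product of the free group on $n$ meridians with $\pi_1(F_1)$, acting through the braid monodromy.

Adding the part over a branch disc kills the section's loop around that disc, so $\gamma_j$ must act trivially. Adding the part over $D$ kills one loop that is already null-homotopic in $\partial N$. Let $\zeta$ be the suitably oriented boundary of a fibre, and let $\bar a_i,\bar b_i$ be the lifts of fixed standard generators of $\pi_1(F_0)$ by the section. Van Kampen's theorem now gives (6). ∎

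## 5. Proof of Theorem 1

For an odd prime $q$, regard $D_q$ as the group of maps $u\mapsto\pm u+s$ of $\mathbb F_q$. Put
$$N_q(\Sigma)=\#\operatorname{Hom}(\pi_1(M\setminus\Sigma),D_q)<\infty .$$

If $\Sigma$ is connected, its meridians are conjugate. So in a solution of (6), the entries of $c$ are either all translations or all reflections. On tuples of translations, braids act by permutations.

Identify the reflection $u\mapsto2a-u$ with $a\in\mathbb F_q$. On tuples of reflections, braids act through the reduction modulo $q$ of the integral representation
$$\sigma_i:(\dots,a,b,\dots)\mapsto(\dots,2a-b,a,\dots). \tag{7}$$
Simultaneous conjugation acts on such tuples by $c\mapsto\pm c+s\mathbf 1$, where $\mathbf 1=(1,\dots,1)$.

In each case of the theorem, we construct connected symplectic surfaces $\Sigma_p$ in the class $2m[F]$, indexed by odd primes. We also find numbers $N_q^0$, independent of $p$, such that
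$$N_p(\Sigma_p)>N_p^0,\qquad N_q(\Sigma_p)=N_q^0\ \text{ for all primes } q>q_0(p). \tag{8}$$
Then $N_q(\Sigma_q)>N_q(\Sigma_p)$ whenever $q>q_0(p)$. A sufficiently fast-growing sequence of primes therefore gives pairwise non-isomorphic fundamental groups.

### Case (a)

Let $\Sigma_p$ be given by Proposition 8 and Lemma 9, with $n=2m$. Let $\Gamma$ be the group generated by the $a_i,b_i,\gamma_j$. Let $\mathcal T$ be the set of $\Gamma$-conjugates of the $\gamma_j$.

**Claim.** *The transpositions underlying $\mathcal T$ generate a transitive subgroup of $S_n$.*

The group $\Gamma$ permutes the orbits of this subgroup, and each $\gamma_j$ preserves every orbit. So the orbits define an unbranched covering of $F$ through which $\Sigma_p\to F$ factors.

Pull everything back to a connected finite cover of $F$ over which this covering is trivial. The preimage of $\Sigma_p$ splits into disjoint closed surfaces, one for each orbit. Each is homologous, in the pulled-back line bundle, to a positive multiple of the zero section. The zero section has positive square, so no two such surfaces can be disjoint. Hence there is only one orbit. This proves the claim and shows that $\Sigma_p$ is connected.

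Let $N_q^0$ count the solutions of (6) in $D_q$ for which all entries of $c$ are equal. Every braid fixes a constant tuple, so $N_q^0$ does not depend on $p$. For $q=p$, the trivial $\varphi$ together with the colouring (2) is a further solution. This proves the first half of (8).

Now fix $p$, and let $(\varphi,c)$ be any solution in $D_q$. The braid action commutes with simultaneous conjugation. So every element of $\Gamma$ takes $c$ to a conjugate of $c$, and every element of $\mathcal T$ fixes $c$. If $c$ consists of translations, the claim shows that it is constant.

Suppose $c$ consists of reflections. For $\gamma=u\sigma_1u^{-1}\in\mathcal T$, the equation $\gamma c=c$ says that
$$L_\gamma(c):=(u^{-1}c)_1-(u^{-1}c)_2=0 .$$
By (7), $L_\gamma$ is an integral linear form on $\mathbb Z^n/\mathbb Z\mathbf 1$. Modulo $2$, the representation (7) is the permutation representation. Thus $L_\gamma\equiv c_i+c_j \pmod 2$, where $(i\,j)$ is the transposition underlying $\gamma$.

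By the claim, we can choose $n-1$ elements of $\mathcal T$ whose transpositions form a spanning tree on $\{1,\dots,n\}$. The determinant of the corresponding forms is odd, hence nonzero, and it does not depend on $q$. If $q$ does not divide it, then $c$ is constant. This proves the second half of (8).

It remains to rule out complex curves. A compact complex surface containing a curve of positive square is projective. By Nori's theorem [N, Proposition 3.27], if $\Sigma$ is a smooth connected curve of positive square in a projective surface $M$, then the kernel of $\pi_1(M\setminus\Sigma)\to\pi_1(M)$ is abelian. For $\Sigma_p$, this kernel contains the meridians and so maps onto the non-abelian group $D_p$. Hence $\Sigma_p$ is not isotopic to a complex curve.

### Case (b)

Let $n=2m\ge4$ and $j=p-1$. Put
$$a_1=(\sigma_1\cdots\sigma_{n-1})\,\sigma_2^{-1}\sigma_1^{\,j}\sigma_2 .$$
Take all other $a_i$ and all $b_i$ trivial, and take $r=0$. Then (5) holds with $d=0$. Let $\Sigma_p$ be the resulting surface. Since $j$ is even, the permutation of $a_1$ is an $n$-cycle independent of $p$. So $\Sigma_p$ is connected.

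For a tuple of reflections $c\in\mathbb F_q^n$, put
$$\lambda=c_1-c_2+\dots-c_n,\qquad v=c_1-2c_2+c_3 .$$
The form $\lambda$ is invariant under (7), and a direct computation gives
$$a_1c=(c_n+2\lambda,\ c_1+jv,\ c_2,\ c_3-jv,\ c_4,\dots,c_{n-1}). \tag{9}$$

For $o=(0,1,\dots,n-1)$ we get $a_1o=o-\mathbf 1$. Hence the action of $a_1$ on $V=\operatorname{span}(\mathbf 1,o)$ does not depend on $p$. Let $N_q^0$ count the solutions of (6) in which $c$ consists of translations or lies in $V$. This number does not depend on $p$ either.

For $q=p$, the tuple of reflections $(0,1,1,0,\dots,0)$ has product $1$, is fixed by $a_1$, and does not lie in $V$. With trivial $\varphi$, it gives $N_p(\Sigma_p)>N_p^0$.

Now let $q$ be an odd prime not dividing the positive integer $p\,(j(3m-4)-m)$. Any solution of (6) by reflections satisfies $a_1c=\pm c+s\mathbf 1$. We show that $c\in V$.

*Sign $+$.* After adding $so$ to $c$, we may assume $a_1c=c$. By (9),
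$$c_2=c_3=c_1+jv,\qquad c_4=\dots=c_n=c_1.$$
Thus $v=-jv$, that is, $pv=0$. So $v=0$ and $c$ is constant.

*Sign $-$.* After subtracting $\frac s2\mathbf 1$, we may assume $a_1c=-c$. Invariance of $\lambda$ forces $\lambda=0$. By (9),
$$c_3=-c_2=c_1+jv,\qquad c_i=(-1)^{i+1}c_1\quad(i\ge4).$$
So $0=\lambda=(n-2)c_1+2c_3$. This gives $c_3=(1-m)c_1$ and $v=(4-3m)c_1$. Substituting into $c_3=c_1+jv$ yields $(j(3m-4)-m)c_1=0$. Hence $c=0$.

This proves (8) in case (b), and completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** Choose a symplectic form $\omega'$ with rational class, close enough to $\omega$ that $K\cdot[\omega']>0$ and that some $\omega'$-compatible almost complex structure $J$ is tamed by $\omega$. If $[\omega]$ is integral, take $\omega'=\omega$.

By Donaldson's theorem [D], for large and sufficiently divisible $k$ there is a connected surface $F$ dual to $k[\omega']$ whose tangent planes are as close to $J$-complex as we wish. Then $F$ is $\omega$-symplectic, $F^2>0$ and $K\cdot F>0$. By Theorem 1(a), $2m[F]$ is rich for all large $m$.

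A four-dimensional Weinstein domain has a handle decomposition with indices at most $2$. So the fundamental group of its boundary maps onto its fundamental group. If the exterior of $\Sigma_p$ were Weinstein, its meridian would therefore be central. But the meridian maps to a reflection under a surjection onto $D_p$. ∎

**Proof of Corollary 3.** First suppose $M$ is neither rational nor ruled. By theorems of Taubes and Liu (see [L, §2]), a minimal model of $M$ has $K\cdot[\omega]\ge0$, with equality only when its canonical class is torsion. Blowing up strictly increases $K\cdot[\omega]$. So either $K$ is torsion or Corollary 2 applies.

Next suppose $M$ is rational or ruled and is not one of the listed manifolds. Then $M$ has some Kähler structure containing a smooth connected curve $F$ of square zero and positive genus:

* For $\mathbb{CP}^2\#k\overline{\mathbb{CP}}^2$ with $k\ge9$, take a fibre of a blown-up rational elliptic surface.
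* For an $S^2$-bundle over a surface of positive genus, take a generic leaf of a flat $\mathbb{CP}^1$-bundle with finite holonomy. Trivial holonomy gives the trivial bundle. Sending one standard pair of generators onto the Klein four-group in $SO(3)$, and the others to $1$, gives the nontrivial bundle. Perform any blow-ups away from the leaf.

The symplectic form on a rational or ruled 4-manifold is unique up to diffeomorphism and deformation [LL]. So we may assume that $\omega$ is deformation equivalent to this Kähler form.

Since $b^+=1$, a nonzero class of square zero pairs nontrivially with every class of positive square. Hence the area of $F$ stays positive along the deformation. The stability theorem of Dorfmeister, Li and Wu [DLW, Theorem 1.3] states that, when $b^+=1$, a symplectic surface is smoothly isotopic to a symplectic surface for any deformation equivalent form that is positive on its class. Now apply Theorem 1(b).

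Finally, suppose $\omega$ is Kähler and $K$ is torsion. Then $M$ is an Enriques surface, a bielliptic surface, a K3 surface or a complex torus. The first two are elliptic. The last two have arbitrarily small deformations that are elliptic; see [K] for K3 surfaces, and for tori perturb the linear complex structure so that a rational 2-plane becomes complex.

A sufficiently small deformation is still tamed by $\omega$. Its smooth fibres are therefore $\omega$-symplectic tori of square zero, and Theorem 1(b) applies. ∎
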